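\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\spa}{\operatorname{span}}
\newcommand{\veps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}

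\title{Lower bounds for polynomial evaluation at any depth, via symbolic minors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a superlinear lower bound for evaluating a polynomial at $n$ fixed points, with no restriction on the circuit. For generic points, evaluation and interpolation both require $\Omega(n\log n/\log\log n)$ gates, whatever the depth and whatever the constants. Shoup and Smolensky (1991) proved a superlinear bound for depth $n^{o(1)}$, and the unrestricted case was left open.

The bound is really about Reed--Solomon codes. It holds for every sparse linear system with hidden variables that defines such a code, and for random evaluation points in any field of quasi-polynomial size. The same method shows that generic Vandermonde matrices have rigidity $\Omega(n\log n)$ at rank $\veps n$, where only a linear bound was known.

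We count independent products of minors, in an argument that can be phrased through the ``numeric to symbolic'' transfer of Garg, Makam, Oliveira and Wigderson. A minor is multilinear in the constants however deep the circuit is, and a product of $\log n$ minors can encode $\Omega(n\log n)$ bits.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Linear maps are the simplest objects an arithmetic circuit can compute, and they are among the hardest for which to prove lower bounds. The degree arguments that work for nonlinear polynomials have nothing to act on. Progress has come in three ways. One can bound the constants in the circuit~\cite{Mor73}. One can bound its depth~\cite{Val77,SS97}. Or one can take a matrix with so many independent entries, or entries of such enormous degree, that a counting argument suffices (see the survey~\cite{Lok09}).

Here we study a classical map for which no such concession is natural: evaluating a polynomial of degree less than $n$ at $n$ points. Over $\C$ this takes $O(n\log^2 n)$ operations~\cite{BM74}. When the points are part of the input, Strassen's degree bound shows that $\Omega(n\log n)$ operations are needed~\cite{Str73}. In many applications, however, the points are fixed once and for all, and anything that depends only on them can be precomputed. The map is then linear, Strassen's argument no longer applies, and counting the $n$ parameters gives only $\Omega(n)$.

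Shoup and Smolensky~\cite{SS97} proved a superlinear bound for this problem under a restriction on depth. Our main result removes the restriction. We know of no earlier superlinear lower bound for unrestricted circuits computing a family of matrices with $O(n)$ parameters and entries of polynomial degree.

Two comments on scope are in order. First, our points are generic, or random, or roots of unity of distinct prime orders. We prove nothing about the discrete Fourier transform, or about any matrix of integers constructible in polynomial time. Second, our bound is a factor $\log\log n$ short of Strassen's. Section~\ref{sec:limits} explains why our count cannot do better.

Throughout, $\F$ is an algebraically closed field, of any characteristic unless we say otherwise. Logarithms are to base $2$.

\subsection{Evaluation with preprocessing}

An {\em arithmetic circuit} is a directed acyclic graph whose sources are variables or elements of $\F$, and whose other vertices are gates $+,-,\times,\div$ of fan-in two. No gate divides by the zero function. Some vertices are marked as outputs, and the {\em size} is the number of gates.

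\begin{definition}[Vandermonde matrix, Reed--Solomon code]
A vector of {\em nodes} is a vector $\bx\in\F^n$ with distinct coordinates. We set
$$
V(\bx)=(x_i^j)_{1\le i\le n,\ 0\le j<n},\qquad
\RS_k(\bx)=\{(f(x_1),\dots,f(x_n)) \mid \deg f<k\}.
$$
\end{definition}

Evaluation is the map $\ba\mapsto V(\bx)\ba$, and interpolation is its inverse. The circuit is chosen after $\bx$, so both its graph and its constants may depend on $\bx$ in any way. A statement holds for {\em generic nodes} if it holds for all nodes outside the zero set of some nonzero polynomial.

\begin{theorem}[\cite{SS97}]\label{thm:SS}
For algebraically independent $x_1,\dots,x_n\in\C$, a circuit of depth $d$ for evaluation or interpolation has size
$\Omega\left(n\log n/\log(2+d/\log n)\right)$.
\end{theorem}

Once $d\ge n^{\Omega(1)}$, this is the trivial bound $\Omega(n)$.

\subsection{Linear descriptions}

We will work in a model that is stronger than circuits and easier to reason about. It is essentially that of codes on graphs with hidden states~\cite{For01}.

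\begin{definition}[Linear description]
A {\em description} of a subspace $C\subseteq\F^n$ is a matrix $A=(A'\mid A'')$ with $n+h$ columns, for some $h\ge 0$, such that
$$
C=\{\bv\in\F^n \mid A'\bv+A''\bu=0 \text{ for some } \bu\in\F^h\}.
$$
The last $h$ columns are called {\em hidden}. The {\em size} of the description is the number of nonzero entries of $A$.
\end{definition}

\begin{example}
A parity check matrix is a description with $h=0$. A circuit of linear gates that encodes $C$ gives a description with one hidden variable for each input and each gate. So does a network of linear gates with feedback loops. Multiplying the coordinates of $C$ by nonzero scalars does not change the least size of a description.
\end{example}

Large distance does not force large descriptions. Superconcentrators with generic weights give maximum distance separable codes of rate $1/2$ with encoders of size $O(n)$~\cite{Val77}. A lower bound has to use more about Reed--Solomon codes than the fact that their minors are nonzero.

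\subsection{Statements of main results}

\begin{theorem}\label{thm:code}
Fix $0<\delta\le 1/2$. Let $n$ be large enough and let $\delta n\le k\le(1-\delta)n$. For generic nodes $\bx$, every description of $\RS_k(\bx)$ has size greater than
$$
\frac{\delta}{6}\cdot\frac{n\log n}{\log\log n}.
$$
\end{theorem}

\begin{theorem}\label{thm:eval}
For generic nodes $\bx$, every arithmetic circuit that multiplies a vector by $V(\bx)$, by $V(\bx)^{-1}$ or by $V(\bx)^{T}$ has size $\Omega(n\log n/\log\log n)$. The same holds for the Cauchy matrix $\big(1/(x_i-x_{n+j})\big)_{1\le i,j\le n}$ of $2n$ generic nodes.
\end{theorem}

The table compares Theorem~\ref{thm:eval} with Theorem~\ref{thm:SS}, omitting constants.
$$
\begin{array}{|c|c|c|}
\hline
\text{Depth} & \text{Shoup--Smolensky} & \text{This paper}\\
\hline
O(\log n) & n\log n & n\log n/\log\log n\\
\hline
2^{\sqrt{\log n}} & n\sqrt{\log n} & n\log n/\log\log n\\
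\hline
\text{unrestricted} & n & n\log n/\log\log n\\
\hline
\end{array}
$$

Theorem~\ref{thm:code} does not care how messages are assigned to codewords. In characteristic zero the assignment need not even be linear.

\begin{corollary}\label{cor:nonlinear}
Suppose that $\F$ has characteristic zero, and let $\delta,n,k,\bx$ be as in Theorem~\ref{thm:code}. Every arithmetic circuit computing a polynomial map with image $\RS_k(\bx)$ has size $\Omega_\delta(n\log n/\log\log n)$.
\end{corollary}

\subsection{Numeric to symbolic transfer}

Our hypothesis is that each choice of nodes has its own small circuit, with no relation between different choices. The following theorem is designed for such situations. A polynomial map is a map whose coordinates are polynomials.

\begin{theorem}[{\cite[Sections 1.5 and 3.2]{GMOW19}}]\label{thm:GMOW}
Let $L:\F^n\to\F^m$ and $M:\F^r\to\F^m$ be polynomial maps with $\im(L)\subseteq\im(M)$, and let $\bz=(z_1,\dots,z_n)$ be indeterminates.
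\begin{enumerate}
\item We have $L(\bz)=M(\bb(\bz))$ for some vector $\bb(\bz)$ of elements of $\overline{\F(\bz)}$.
\item In characteristic zero, we have $L(\bz+\bc)=M(\bp(\bz))$ for some $\bc\in\F^n$ and some vector $\bp(\bz)$ of formal power series.
\end{enumerate}
\end{theorem}

The theorem was introduced to prove barriers. In~\cite[Section 9]{GMOW19} it is also proposed as a route to lower bounds: place the coordinates of $L$ in the span of a few monomials in $\bb(\bz)$, and contradict linear independence. Our argument can be put in that form, with $\bz$ standing for the nodes and $\bb(\bz)$ for the precomputed constants. The second part of the theorem is what reduces nonlinear encoders to linear ones.

\subsection{Results on rigidity and on concrete nodes}

The {\em rigidity} $R_\Gamma(r)$ of a matrix $\Gamma$ is the least number of entries that must be changed to make its rank at most $r$~\cite{Val77}. Lokam~\cite{Lok00} showed that generic Vandermonde matrices have rigidity $\Omega(n^2)$ for $r\le\veps\sqrt n$. For $r$ well above $\sqrt n$, the best bound we know of is $\Omega(\frac{n^2}{r}\log\frac nr)$, which uses only that minors are nonzero~\cite{Fri93,SSS97}. At $r=\veps n$ it is linear. We improve it in two ways. A {\em generator matrix} of a code is a matrix whose columns are a basis of the code.

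\begin{theorem}\label{thm:rigid}
For every $0<\delta\le1/2$ there is $\veps>0$ with the following property. Let $n$ be large enough and let $\delta n\le k\le(1-\delta)n$. For generic nodes $\bx$, every generator matrix $\Gamma$ of $\RS_k(\bx)$ satisfies
$$R_\Gamma(\veps n)>\veps n\log n.$$
In particular, $R_{V(\bx)}(\veps n)>\veps n\log n$.
\end{theorem}

\begin{theorem}\label{thm:rigid2}
There is $\veps>0$ such that, for generic nodes $\bx$ and all integers $\sqrt n\le r\le\veps n$,
$$
R_{V(\bx)}(r)=\Omega\left(\frac{n^3}{r^2\log^2(n/r)}\right).
$$
\end{theorem}

Goldreich and Tal~\cite{GT18} proved the similar bound $\Omega(n^3/(r^2\log n))$ for random Toeplitz matrices, by a different argument. Neither of our bounds reaches the rigidity $n^{1+\Omega(1)}$ at rank $\veps n$ that Valiant's program asks for.

Finally, generic nodes can be replaced by more concrete ones.

\begin{theorem}\label{thm:nodes}
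Let $n$ be large enough.
\begin{enumerate}
\item {\bf Roots of unity:} Over $\C$, all the results above hold for the nodes $x_j=\exp(2\pi\sqrt{-1}/p_j)$, where the $p_j$ are distinct primes larger than the square of the number of nodes.
\item {\bf Random nodes:} Fix $\delta$ and $k$ as above, and let $\Lambda\subseteq\F$ be a finite set with $|\Lambda|\ge n^{\log n}$. The conclusions of Theorems~\ref{thm:code} and~\ref{thm:rigid} hold for all vectors of nodes in $\Lambda^n$, with at most $2^{-n}|\Lambda|^n$ exceptions.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:eval} is deduced from Theorem~\ref{thm:code} one vector of nodes at a time. It therefore holds for random integers with $O(\log^2 n)$ bits, and for random elements of a finite field of size at least $n^{\log n}$ (or $(2n)^{\log 2n}$, for the Cauchy matrix).

\subsection{Organization}

Section~\ref{sec:notation} fixes notation. Section~\ref{sec:ideas} recalls the argument of Shoup and Smolensky and explains what we change. Section~\ref{sec:transfer} gives a form of the transfer for spans, and Section~\ref{sec:products} constructs many independent products of minors. We prove the circuit lower bounds in Section~\ref{sec:circuits}, the rigidity bounds in Section~\ref{sec:rigidity}, and Theorem~\ref{thm:nodes} in Section~\ref{sec:nodes}. Section~\ref{sec:limits} discusses what remains open.

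\section{Notation}\label{sec:notation}

We write $[n]=\{1,\dots,n\}$. For a matrix $\Gamma$, we write $\Gamma_{I,J}$ for the submatrix with rows $I$ and columns $J$, and $\Gamma_I$ if all columns are kept. The empty determinant is $1$.

Monomials in $\bz$ are ordered lexicographically, with $z_n>\dots>z_1$. The leading monomial of a product is the product of the leading monomials. Polynomials with distinct leading monomials are linearly independent.

\begin{definition}[Span of products]
For a polynomial map $M=(M_1,\dots,M_m)$ and $t\ge1$, set
$$
\spa_t(M)=\spa_\F\big(M_{i_1}M_{i_2}\cdots M_{i_t}\mid i_1,\dots,i_t\in[m]\big),
\qquad h_M(t)=\dim\spa_t(M).
$$
\end{definition}

Deleting coordinates of $M$ cannot increase $h_M(t)$.

\begin{definition}[Vandermonde determinants]
For a $k$-element subset $I\subseteq[n]$, set
$$\Delta_I(\bz)=\prod_{i,j\in I,\ i<j}(z_j-z_i).$$
We write $\Delta$ for the polynomial map with all these coordinates. For $Z\subseteq[n]$, we write $\Delta^Z$ for the map with the coordinates $I\subseteq Z$.
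\end{definition}

The first $k$ columns of $V(\bx)$ form a generator matrix of $\RS_k(\bx)$, and its maximal minors are the $\Delta_I(\bx)$. The maximal minors of any other generator matrix are a nonzero multiple of these.

We use the standard estimates $\binom{a+b}{a}\le(e(1+b/a))^a$ and $\sum_{i\le r}\binom ni\le(en/r)^r$ for $0<r\le n$. The right hand sides are increasing in $a$ and in $r$, respectively.

\section{The earlier proof strategy and new ideas}\label{sec:ideas}

This section is motivation only. The proofs in later sections do not depend on it.

\subsection{Bounded depth: proof sketch}

The argument of~\cite{SS97} can be arranged in three steps.

\begin{enumerate}
\item {\bf Symbolic constants:} Suppose that a linear circuit with $s$ wires and depth $d$ computes $V(\bz)$, where $\bz$ is transcendental. Each entry is a sum over paths, so it is a polynomial of degree at most $d$ in the $s$ constants.

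\item {\bf Many independent products:} Choose one entry from each row and multiply them. This gives $n^n$ different monomials in $\bz$.

\item {\bf A small ambient span:} These products have degree at most $dn$ in the constants. Hence $\binom{s+dn}{s}\ge n^n$, which gives Theorem~\ref{thm:SS}.
\end{enumerate}

Counting independent products is thus Shoup and Smolensky's idea. It was used for rigidity by Lokam~\cite{Lok00}, for elusive functions by Raz~\cite{Raz10}, and for matrix factorization by Kumar and Volk~\cite{KV21}. See~\cite{Nar26} for recent lower bounds from the related notion of sumset expansion.

\subsection{New ideas from minors}

Depth enters in the last step. The $n$ paths may all run along the same long stretch of wires, so that each constant on this stretch can appear to any power up to $n$. Each wire then accounts for $\log n$ bits, and $O(n)$ wires account for everything.

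Determinants do not allow this. By the Lindstr\"om--Gessel--Viennot lemma~\cite{Lin73,GV85}, a minor is a signed sum over systems of {\em disjoint} paths, so it uses each constant at most once. For descriptions the reason is even simpler: the maximal minors of a code are minors of its description, and a determinant is multilinear in its entries. Products of $t$ minors therefore span a space of dimension at most $(t+1)^s$, at any depth.

There is a price. An $n\times n$ matrix has fewer than $4^n$ minors, so a single minor carries only $O(n)$ bits. We show that this rate can be sustained for $t\approx\log n$ factors: their products span a space of dimension $2^{\Omega(nt)}$. Comparing the two counts gives $s\log(t+1)=\Omega(nt)$.

Minors also suit rigidity. A matrix of rank $\veps n$ has about $2\veps n^2$ parameters, which is far too many to count. But it has only $2^{O(\veps\log(1/\veps)n)}$ nonzero minors.

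\section{Numeric to symbolic transfer for spans}\label{sec:transfer}

Different nodes may use different circuit graphs, so a single graph need only serve a dense set of nodes. We state the first part of Theorem~\ref{thm:GMOW} under this weaker hypothesis. The Nullstellensatz proof of~\cite{GMOW19} adapts directly. For polynomial maps $L:\F^n\to\F^m$ and $M:\F^r\to\F^m$, set
$$X(L,M)=\{\bx\in\F^n\mid L(\bx)\in\im(M)\}.$$

\begin{proposition}\label{prop:dense}
If $X(L,M)$ is Zariski dense in $\F^n$, then $L(\bz)=M(\bb(\bz))$ for some vector $\bb(\bz)$ of elements of $\overline{\F(\bz)}$.
\end{proposition}

\begin{proof}
Let $\K=\F(\bz)$. Suppose that the polynomials $M_i(\by)-L_i(\bz)\in\K[\by]$ have no common zero in $\overline{\K}^{\,r}$. By the Nullstellensatz they generate the unit ideal of $\K[\by]$. Clearing denominators gives
$$
\sum_i g_i(\by,\bz)\big(M_i(\by)-L_i(\bz)\big)=q(\bz),
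$$
with $g_i\in\F[\by,\bz]$ and $0\ne q\in\F[\bz]$. Then $q$ vanishes on $X(L,M)$, which contradicts density.
\end{proof}

\begin{corollary}\label{cor:span}
If $h_L(t)>h_M(t)$ for some $t$, then $X(L,M)$ lies in a hypersurface.
\end{corollary}

\begin{proof}
Otherwise Proposition~\ref{prop:dense} applies. The substitution $\by\mapsto\bb(\bz)$ is a homomorphism of $\F$-algebras that sends each $M_i$ to $L_i$. It maps $\spa_t(M)$ onto $\spa_t(L)$, so $h_L(t)\le h_M(t)$.
\end{proof}

For concrete nodes we have to know an equation of the hypersurface. The next lemma supplies one. It is the usual annihilator argument (compare~\cite{Raz10}), and it gives a second proof of the corollary for the maps that we use.

\begin{lemma}\label{lem:effective}
Suppose that $L$ and $M$ have coefficients in the prime field of $\F$, and that $h_L(t)>h_M(t)$. Then some nonzero $P\in\spa_t(L)$, with coefficients in the prime field, vanishes on $X(L,M)$.
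\end{lemma}

\begin{proof}
Choose $h_M(t)+1$ linearly independent products $L_{i_1}\cdots L_{i_t}$. The corresponding products $M_{i_1}\cdots M_{i_t}$ are linearly dependent. Their coefficients lie in the prime field, so they satisfy a nontrivial linear relation over it. Let $P$ be the same linear combination of the products $L_{i_1}\cdots L_{i_t}$. Then $P\ne0$. If $L(\bx)=M(\by)$, the relation gives $P(\bx)=0$.
\end{proof}

\section{Products of Vandermonde determinants}\label{sec:products}

The leading monomial of $\Delta_I$ is
\begin{equation}\label{eq:lead}
\prod_{j\in I}z_j^{\,|\{i\in I\,\mid\, i<j\}|}.
\end{equation}
So if $I$ begins with an initial segment of length $2^{\tau-1}$, all later exponents are shifted by $2^{\tau-1}$. With one such shift for each factor, the exponent of a variable in a product records, in binary, which factors contain it.

\begin{lemma}\label{lem:products}
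Let $m,t\ge1$ satisfy $m+2^{t-1}\le\min(k,n-k)$. Then
$$
h_\Delta(t)\ge\binom{t}{\lfloor t/2\rfloor}^{m}.
$$
\end{lemma}

\begin{proof}
Divide $[n]$, from left to right, into a {\em head} of $2^{t-1}$ elements, then $m$ consecutive {\em pairs}, and then a {\em tail} of $n-2^{t-1}-2m$ elements.

Choose subsets $T_1,\dots,T_m\subseteq[t]$, each of size $\lfloor t/2\rfloor$. For $\tau\in[t]$, let $I_\tau$ consist of
\begin{itemize}
\item the first $2^{\tau-1}$ elements of the head;
\item for each $a\in[m]$, the first element of the $a$-th pair if $\tau\in T_a$, and the second element otherwise;
\item the first $k-m-2^{\tau-1}$ elements of the tail.
\end{itemize}
The last number is nonnegative because $m+2^{t-1}\le k$. It is at most the length of the tail because $m+2^{t-1}\le n-k$. Thus $I_\tau$ is well defined and has $k$ elements.

Let $j$ be the first element of the $a$-th pair. If $\tau\in T_a$, then exactly $2^{\tau-1}+a-1$ elements of $I_\tau$ precede $j$. If $\tau\notin T_a$, then $j\notin I_\tau$. By~\eqref{eq:lead}, the exponent of $z_j$ in the leading monomial of $\Delta_{I_1}\cdots\Delta_{I_t}$ is
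$$
(a-1)\lfloor t/2\rfloor+\sum_{\tau\in T_a}2^{\tau-1}.
$$
This number determines $T_a$. Different choices of $(T_1,\dots,T_m)$ therefore give products with different leading monomials.
\end{proof}

We now fix the parameters used for Theorems~\ref{thm:code} and~\ref{thm:rigid}. Given $\delta$ and $\delta n\le k\le(1-\delta)n$, set
\begin{equation}\label{eq:params}
m=\lfloor\delta n/4\rfloor,\qquad t=\lfloor\log m\rfloor,\qquad n'=n-\lfloor\delta n/2\rfloor.
\end{equation}
Note that $t=(1-o(1))\log n$. Sets $Z\ne[n]$ in the next corollary are needed only for random nodes.

\begin{corollary}\label{cor:products}
For $n$ large enough and every $Z\subseteq[n]$ with $|Z|\ge n'$, we have $h_{\Delta^Z}(t)\ge2^{\delta nt/5}$.
\end{corollary}

\begin{proof}
Both $k$ and $|Z|-k$ are at least $\delta n/2$, which is at least $m+2^{t-1}$. So Lemma~\ref{lem:products} applies to the variables indexed by $Z$. Since $\binom{t}{\lfloor t/2\rfloor}\ge2^t/(t+1)$, we get
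$$\log h_{\Delta^Z}(t)\ge m\big(t-\log(t+1)\big)=(1/4-o(1))\delta nt.\qedhere$$
\end{proof}

\section{Lower bounds for descriptions and circuits}\label{sec:circuits}

\subsection{Descriptions}

For a matrix $A$ and a set $I$ of its columns, let $A^{(I)}$ be the matrix obtained by deleting these columns. Let $\sigma(I)=(-1)^{\sum_{i\in I}i}$.

\begin{lemma}\label{lem:normal}
Let $C\subseteq\F^n$ have dimension $k$, with $0<k<n$, and let $\Gamma$ be a generator matrix of $C$. Suppose that $C$ has a description of size at most $s$. Then it has a description $A$ of size at most $s$, with $\rho\le s$ rows and $k+\rho$ columns, such that
$$
\det\Gamma_I=\sigma(I)\det A^{(I)}\qquad\text{for all } I\subseteq[n] \text{ with } |I|=k.
$$
\end{lemma}

\begin{proof}
The subspace described depends on the hidden columns only through their span. So we may delete hidden columns until the remaining $h$ of them are independent. Next, delete rows until the remaining $\rho$ rows are a basis of the row space. This does not change the kernel, so the hidden columns stay independent. Each row is nonzero, so $\rho\le s$.

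The projection $\ker A\to C$ is onto by definition. It is injective because the hidden columns are independent. Hence $n+h-\rho=k$, and in particular $\rho\ge1$. Lift the columns of $\Gamma$ to a basis of $\ker A$. This gives a matrix $\widetilde\Gamma$ whose first $n$ rows form $\Gamma$. By Lemma~\ref{lem:jacobi}, there is $\lambda\ne0$ with $\det\widetilde\Gamma_I=\lambda\,\sigma(I)\det A^{(I)}$ for all $I$. Multiply one row of $A$ by $\lambda$.
\end{proof}

\begin{definition}[Pattern]
A {\em pattern} $E$ of size at most $s$ consists of an integer $\rho$ with $n-k\le\rho\le s$, together with a set of at most $s$ positions in a $\rho\times(k+\rho)$ matrix. Let $A_E(\by)$ have distinct variables in these positions and zeros elsewhere. The polynomial map $M^E$ has coordinates
$$
M^E_I(\by)=\sigma(I)\det A_E(\by)^{(I)},\qquad I\subseteq[n],\ |I|=k.
$$
\end{definition}

\begin{lemma}\label{lem:pattern}
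If $\RS_k(\bx)$ has a description of size at most $s$, then $\bx\in X(\Delta,M^E)$ for some pattern $E$ of size at most $s$. For every such pattern, $h_{M^E}(t)\le(t+1)^s$.
\end{lemma}

\begin{proof}
For the first claim, apply Lemma~\ref{lem:normal} to the first $k$ columns of $V(\bx)$. For the second, each variable occupies one position, so each $M^E_I$ has degree at most one in each variable. A product of $t$ coordinates has degree at most $t$ in each of at most $s$ variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:code}]
Let $s=\lfloor\frac{\delta}{6}\,n\log n/\log\log n\rfloor$, and take $t$ from~\eqref{eq:params}. For large $n$ and every pattern $E$ of size at most $s$,
\begin{equation}\label{eq:gap1}
\log h_{M^E}(t)\le s\log(t+1)=(1+o(1))\,\delta nt/6<\delta nt/5.
\end{equation}
By Corollaries~\ref{cor:products} and~\ref{cor:span}, each $X(\Delta,M^E)$ lies in a hypersurface. There are finitely many patterns. By Lemma~\ref{lem:pattern}, nodes outside all these hypersurfaces admit no description of size at most $s$.
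\end{proof}

\subsection{Circuits}

We pass from circuits to descriptions by the standard device of differentiating each gate. Call a point $\bw$ {\em regular} for a circuit if no division by zero occurs on input $\bw$. The regular points form a nonempty Zariski open set.

\begin{lemma}\label{lem:linearize}
Let a circuit of size $s$ compute a rational map $\Phi$ from $\F^m$ to $\F^n$, and let $\bw$ be a regular point.
\begin{enumerate}
\item For each coordinate subspace $U\subseteq\F^m$, the space $d\Phi_\bw(U)$ has a description of size at most $3s+2n$.
\item The space $\ker d\Phi_\bw$ has a description of size at most $3s+n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Introduce an unknown $\dot g$ for each input variable and each gate $g$, and put $\dot g=0$ for constants. If the gate $g$ has arguments $g_1,g_2$, the chain rule at $\bw$ reads $\dot g=\alpha\dot g_1+\beta\dot g_2$ for some $\alpha,\beta\in\F$. These $s$ equations have at most $3s$ nonzero coefficients. Their solutions are parametrized freely by the unknowns at the inputs, and the unknowns at the outputs are the image of these under $d\Phi_\bw$.

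For (1), make all these unknowns hidden, and set those of the inputs outside $U$ to zero. Add an equation $v_i=\dot g$ for the $i$-th output $g$. For (2), hide only the unknowns of the gates, and add an equation $\dot g=0$ for each output $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eval}]
A linear map is its own differential. We show in each case that a circuit of size $s$ gives a description of size $3s+O(n)$ of a Reed--Solomon code, and then apply Theorem~\ref{thm:code} with $\delta=1/3$. Let $k=\lfloor n/2\rfloor$.

The matrix $V(\bx)$ maps the span of the first $k$ coordinate vectors onto $\RS_k(\bx)$. The last $n-k$ rows of $V(\bx)^{-1}$ have kernel $\RS_k(\bx)$. The first $n-k$ rows of $V(\bx)^T$ have kernel $\RS_{n-k}(\bx)^\perp$. This dual code is $\RS_k(\bx)$ with its $i$-th coordinate divided by $\prod_{j\ne i}(x_i-x_j)$. Lemma~\ref{lem:linearize} applies in all three cases.

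For the Cauchy matrix $K$, mark the inputs as additional outputs, so that the circuit computes $\ba\mapsto(K\ba,\ba)$. The polynomial
$$f(\xi)=\sum_{j=1}^n a_j\prod_{l\in[n],\ l\ne j}(\xi-x_{n+l})$$
ranges over all polynomials of degree less than $n$. It satisfies
$$
f(x_i)=(K\ba)_i\prod_{l}(x_i-x_{n+l}),\qquad f(x_{n+j})=a_j\prod_{l\ne j}(x_{n+j}-x_{n+l}).
$$
So the image of the circuit is $\RS_n(x_1,\dots,x_{2n})$, up to a scaling of coordinates.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonlinear}]
Let $\Phi$ be the polynomial map, and let $L:\F^k\to\F^n$ be a linear map with image $\RS_k(\bx)$. Then $\im(L)\subseteq\im(\Phi)$. By Theorem~\ref{thm:GMOW}(2), we have $L(\bz+\bc)=\Phi(\bp(\bz))$ for some power series $\bp$. Comparing linear terms gives
$$L=d\Phi_{\bp(0)}\circ d\bp_0.$$
Hence $d\Phi$ has rank at least $k$ at $\bp(0)$, and so on a nonempty open set. Choose a regular point $\bw$ in this set. Since $\Phi$ takes values in the linear space $\RS_k(\bx)$, so does $d\Phi_\bw$. Its image is therefore all of $\RS_k(\bx)$. Now apply Lemma~\ref{lem:linearize}(1) and Theorem~\ref{thm:code}.
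\end{proof}

\section{Lower bounds for rigidity}\label{sec:rigidity}

The plan is the same, with a different map $M$. We make the small minors of the low rank part into variables of their own.

\begin{lemma}\label{lem:sparse}
Let $p,q\le n$, let $k\le\min(p,q)$, and let $0<r\le n$ and $s\ge1$. Let $E$ be a set of at most $s$ positions in a $p\times q$ matrix. There is a polynomial map $N^E$ with integer coefficients and the following properties.
\begin{enumerate}
\item If $S$ is supported on $E$ and $B$ has rank at most $r$, then every scalar multiple of the vector of $k\times k$ minors of $S+B$ lies in $\im(N^E)$.
\item For all $t\ge 1$, we have $h_{N^E}(t)\le(en/r)^{2rt}\binom{s+tk}{s}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|I|=|J|=k$, the expansion of the determinant of a sum is
$$
\det(S+B)_{I,J}=\sum_{I'\subseteq I,\ J'\subseteq J,\ |I'|=|J'|}\pm\det S_{I\setminus I',\,J\setminus J'}\cdot\det B_{I',J'},
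$$
with signs that depend only on the index sets. The terms with $|I'|>r$ vanish. In the other terms, replace the entries of $S$ in $E$ by variables $\by$. Replace each $\det B_{I',J'}$, including the empty one, by a variable $w_{I',J'}$. Let $N^E_{I,J}(\by,\bw)$ be the result. It is a linear form in $\bw$, so scalars can be absorbed into $\bw$. This proves (1).

There are at most $(en/r)^{2r}$ variables $w_{I',J'}$. A product of $t$ coordinates is homogeneous of degree $t$ in $\bw$, and has degree at most $tk$ in $\by$. Counting monomials gives (2).
\end{proof}

\subsection{Linear rank}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Choose $0<\veps\le\delta/10$ with $4\veps\log(e/\veps)<\delta/5$. Take $t$ from~\eqref{eq:params}, and set $r=\veps n$ and $s=\lfloor\veps n\log n\rfloor$. For large $n$ we have $s\le2\veps nt$, and therefore
$$
\binom{s+tk}{s}\le\Big(e\Big(1+\frac1{2\veps}\Big)\Big)^{2\veps nt}\le(e/\veps)^{2\veps nt}.
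$$
Apply Lemma~\ref{lem:sparse} with $p=n$ and $q=k$. For every set $E$ of at most $s$ positions,
\begin{equation}\label{eq:gap2}
\log h_{N^E}(t)\le4\veps\log(e/\veps)\,nt<\delta nt/5.
\end{equation}
By Corollaries~\ref{cor:products} and~\ref{cor:span}, each $X(\Delta,N^E)$ lies in a hypersurface.

Suppose that some generator matrix $\Gamma$ of $\RS_k(\bx)$ has $R_\Gamma(r)\le s$. The vector $\Delta(\bx)$ is a multiple of the vector of maximal minors of $\Gamma$. So $\bx\in X(\Delta,N^E)$ for one of the finitely many $E$, and this fails for generic $\bx$. The claim about $V(\bx)$ follows because a matrix is at least as rigid as its first $k$ columns.
\end{proof}

\subsection{Smaller rank}

For smaller $r$ we use smaller minors, and we vary their columns as well as their rows.

\begin{lemma}\label{lem:products2}
Let $u,k\ge1$ satisfy $uk+u^2\le n$. Let $L$ be the map whose coordinates are the $k\times k$ minors of $V(\bz)$. Then $h_L(u)\ge(u!\,u^u)^k$.
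\end{lemma}

\begin{proof}
The minor with rows $i_1<\dots<i_k$ and columns $j_1<\dots<j_k$ has leading monomial $z_{i_1}^{j_1}\cdots z_{i_k}^{j_k}$.

Let $a$ range over $\{0,\dots,k-1\}$, and let $\tau$ range over $\{0,\dots,u-1\}$. For each $a$, choose a permutation $\pi_a$ of $\{0,\dots,u-1\}$. For each pair $(a,\tau)$, choose an offset $o_{a,\tau}\in\{0,\dots,u-1\}$. The $\tau$-th minor has
$$
\text{rows }\ au+\pi_a(\tau)+1\qquad\text{and columns }\ (a+\tau)u+o_{a,\tau},\qquad 0\le a<k.
$$
Both sequences increase strictly with $a$, and the column indices are less than $uk+u^2\le n$.

Each of the first $uk$ rows belongs to exactly one of these $u$ minors. In the leading monomial of their product, the variable $z_{au+b+1}$, with $0\le b<u$, has exponent $(a+\tau)u+o_{a,\tau}$, where $\tau=\pi_a^{-1}(b)$. Division by $u$ recovers $\tau$ and $o_{a,\tau}$. So the leading monomial determines all the choices.
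\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid2}]
Set
$$
u=\left\lfloor\frac{n}{8r\log(en/r)}\right\rfloor,\qquad k=\left\lfloor\frac{n}{2u}\right\rfloor,\qquad \ell=uk.
$$
If $\veps$ is small enough, then $r\le\veps n$ gives $u\ge6$. From $r\ge\sqrt n$ we get $u^2\le n/2$. Thus $n/4\le\ell\le n/2$, and Lemma~\ref{lem:products2} gives $h_L(u)\ge(u^2/e)^\ell$.

Let $s=\lfloor\ell u^2/30\rfloor$. The choice of $u$ gives $(en/r)^{2ru}\le2^{n/4}\le2^\ell$. Apply Lemma~\ref{lem:sparse} with $p=q=n$. For every set $E$ of at most $s$ positions,
\begin{equation}\label{eq:gap3}
h_{N^E}(u)\le2^\ell\binom{s+\ell}{\ell}\le\big(2e(1+u^2/30)\big)^\ell<(u^2/e)^\ell,
\end{equation}
where the last step uses $u\ge6$. By Corollary~\ref{cor:span}, generic nodes lie in none of the sets $X(L,N^E)$. For such nodes,
$$R_{V(\bx)}(r)>\ell u^2/30\ge nu^2/120.$$
Finally, $u\ge n/(16r\log(en/r))$, and there are only finitely many values of $r$.
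\end{proof}

\section{Roots of unity and random nodes}\label{sec:nodes}

In each of the proofs above, the exceptional nodes lie in finitely many sets $X(L,M)$, where $L$ and $M$ have integer coefficients. By~\eqref{eq:gap1}, \eqref{eq:gap2} and~\eqref{eq:gap3}, Lemma~\ref{lem:effective} applies to each of these sets. The polynomial that it provides is a combination of products of at most $n$ minors of $V(\bz)$. So it has degree less than $n^2$ in each variable.

\begin{proof}[Proof of Theorem~\ref{thm:nodes}(1)]
The numbers $\prod_j x_j^{e_j}$ with $0\le e_j\le p_j-2$ are a basis over $\Q$ of the cyclotomic field of order $p_1\cdots p_n$. Since $p_j-2\ge n^2-1$, no nonzero rational polynomial with individual degrees less than $n^2$ vanishes at $\bx$. So $\bx$ lies in none of the exceptional sets.
\end{proof}

For random nodes, one equation per pattern is too few for a union bound. We use an equation for every large set of coordinates, together with the usual count of standard monomials.

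\begin{lemma}\label{lem:footprint}
Let $X\subseteq\Lambda^n$. Suppose that for every $Z\subseteq[n]$ with $|Z|=n'$, some nonzero polynomial $P_Z$ in the variables indexed by $Z$, with individual degrees at most $D$, vanishes on $X$. Then
$$|X|\le2^n|\Lambda|^{n'}D^{n-n'}.$$
\end{lemma}

\begin{proof}
Call a monomial {\em standard} if it is not the leading monomial of a polynomial vanishing on $X$. The standard monomials are a basis of the space of functions on $X$, so there are $|X|$ of them. Their exponents are less than $|\Lambda|$, because $\prod_{\lambda\in\Lambda}(z_i-\lambda)$ vanishes on $X$.

If a monomial has exponents at least $D$ on a set $Z$ of size $n'$, then it is divisible by the leading monomial of $P_Z$, and is not standard. So for each standard monomial there is a set of $n'$ coordinates outside which all exponents are less than $D$. There are at most $2^n$ such sets.
\end{proof}

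\begin{proof}[Proof of Theorem~\ref{thm:nodes}(2)]
Take $t$ and $n'$ from~\eqref{eq:params}. Let $M$ be one of the maps $M^E$ from the proof of Theorem~\ref{thm:code}, or one of the maps $N^E$ from the proof of Theorem~\ref{thm:rigid}. Let $X=X(\Delta,M)\cap\Lambda^n$.

For $|Z|=n'$, apply Lemma~\ref{lem:effective} to $\Delta^Z$ and the corresponding coordinates of $M$. Its hypothesis holds by Corollary~\ref{cor:products} and by~\eqref{eq:gap1} or~\eqref{eq:gap2}. We obtain polynomials $P_Z$ as in Lemma~\ref{lem:footprint}, with $D=n^2$. Hence
$$
\frac{|X|}{|\Lambda|^n}\le2^n\left(\frac{n^2}{|\Lambda|}\right)^{\lfloor\delta n/2\rfloor}\le2^{-(\delta/2-o(1))\,n\log^2n}.
$$

It remains to count the maps $M$. In Theorem~\ref{thm:code} we have $s=o(n\log n)$, so the number of patterns is at most
$$s\big(s(n+s)+1\big)^s=2^{o(n\log^2n)}.$$
In Theorem~\ref{thm:rigid} we have $s\le\veps n\log n$ and $\veps\le\delta/10$, so the number of sets $E$ is at most
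$$(n^2+1)^s\le2^{0.3\,\delta n\log^2n}.$$
The union of all the sets $X$ therefore has density at most $2^{-n}$ in $\Lambda^n$, for large $n$.
\end{proof}

\section{Limits of the count, and remaining questions}\label{sec:limits}

Our lower bound for descriptions is $\log h_\Delta(t)/\log(t+1)$. There are at most $2^n$ sets $I$, and a product of $t$ of the $\Delta_I$ has individual degrees less than $tn$. So
$$h_\Delta(t)\le\min\big(2^{nt},(tn)^n\big).$$
The first estimate for $t\le\log n$, and the second for $t\ge\log n$, show that the ratio is $O(n\log n/\log\log n)$ for every $t$. Lemma~\ref{lem:products} is thus optimal for this purpose, up to a constant factor. We do not know whether $\Omega(n\log n)$ gates are needed at unrestricted depth.

The count depends on the entries having high degree in the parameters. For a matrix whose entries are linear in $O(n)$ parameters, such as a generic Toeplitz matrix, products of $t$ minors span a space of dimension $(t+1)^{O(n)}$, and we get nothing superlinear. A superlinear bound for Toeplitz matrices would imply one for the discrete Fourier transform.

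Finally, Theorem~\ref{thm:rigid} leaves open whether generic Vandermonde matrices are rigid in Valiant's sense. The Fourier matrix, which is a special Vandermonde matrix, is not~\cite{DL20}.

\appendix
\section{Minors of a matrix and of its kernel}

The following classical duality was used in Lemma~\ref{lem:normal}.

\begin{lemma}\label{lem:jacobi}
Let $A$ be a $\rho\times(k+\rho)$ matrix of rank $\rho$, and let the columns of $\widetilde\Gamma$ be a basis of $\ker A$. There is $\lambda\ne0$ such that $\det\widetilde\Gamma_I=\lambda\,\sigma(I)\det A^{(I)}$ for every $k$-element subset $I\subseteq[k+\rho]$.
\end{lemma}

\begin{proof}
Choose a $k\times(k+\rho)$ matrix $Y$ such that $Y\widetilde\Gamma$ is the identity, and let $W$ be the square matrix with $Y$ on top of $A$. If $W\bv=0$, then $\bv=\widetilde\Gamma\bc$ for some $\bc$, and $\bc=Y\bv=0$. So $W$ is invertible. Since $W\widetilde\Gamma$ is an identity block on top of a zero block, the first $k$ columns of $W^{-1}$ form $\widetilde\Gamma$. Jacobi's identity for the minors of an inverse gives
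$$
\det\widetilde\Gamma_I=\det(W^{-1})_{I,[k]}=\frac{\sigma([k])}{\det W}\,\sigma(I)\det A^{(I)}.\qedhere
$$
\end{proof}

\end{document}
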